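\documentclass[11pt]{amsart}
\usepackage[text={6.1in,8.5in},centering]{geometry}
\usepackage{amssymb,amsmath,amsthm,esint,enumerate}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newcommand{\ph}{\varphi}
\newcommand{\epsi}{\varepsilon}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{Arc length in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A curve can be parametrized so that its Lipschitz constant is its average speed. We show that, up to a constant, the same is true for maps from an $n$-manifold to any metric space, provided the average is taken in $L^p$ for some $p>n$. It follows that every closed quasiregularly elliptic manifold is elliptic in the sense of Gromov, and that nullhomotopic loops in a finite complex have linear nullhomotopies exactly when the fundamental group has at most quadratic Dehn function. We also solve Guth's sponge problem in all dimensions up to a subpolynomial factor.
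\end{abstract}
\maketitle

\section{Introduction}

Gromov's quantitative homotopy theory \cite{GrMS,GrQHT} measures a map by its Lipschitz constant. To show that a homotopy class has no small representative, one usually estimates an integral. To show that it has one is harder, because a Lipschitz bound must hold at every point and every scale at once. Berdnikov and Manin \cite{BM} identified a class of simply connected targets, the scalable spaces, for which the integral estimates are attained. With Guth \cite{BGM} they showed that for other formal manifolds the estimate on degree is missed by a logarithmic factor. The constructions in both papers rest on the rational homotopy theory of the target.

In this paper we give a construction of efficient maps which makes no use of the target. We show that an integral bound on the derivative can be converted to a pointwise bound by changing coordinates in the domain. This gives access to problems in which the fundamental group puts rational homotopy theory out of reach.

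\subsection{Nullhomotopies, ellipticity, sponges}
We begin with three such problems. The first goes back to Gromov and to Ferry and Weinberger \cite{FW}, and one of the main results of \cite{BM} answers it for formal simply connected targets.

\begin{question} \label{Q1}
For which finite complexes $Y$ do nullhomotopic $L$-Lipschitz maps to $Y$ have $O(L+1)$-Lipschitz nullhomotopies?
\end{question}

When $Y$ is not simply connected, this is already a problem for maps from the circle. An $O(L)$-Lipschitz disk has area $O(L^2)$, so $\pi_1(Y)$ must satisfy a quadratic isoperimetric inequality. In the other direction, Papasoglu \cite{Pap} showed that the asymptotic cones of such a group are simply connected. Lytchak, Wenger and Young \cite{LWY} showed that Lipschitz loops in these cones bound $\alpha$-H\"older disks for every $\alpha<1$, leaving the Lipschitz case open.

The second problem concerns two properties introduced by Gromov in \cite{GrMS}. A closed oriented Riemannian $n$-manifold $M$ is \emph{elliptic} if there is a Lipschitz map $f:\R^n\to M$ with
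\[\limsup_{R\to\infty}R^{-n}\int_{B(0,R)}f^*d\vol_M>0.\]
For formal simply connected manifolds this is equivalent to scalability \cite{BGM}. The manifold is \emph{quasiregularly elliptic} if there is a nonconstant continuous map $f:\R^n\to M$ of class $W^{1,n}_{\mathrm{loc}}$ with $|Df|^n\le K\det Df$ almost everywhere, for some $K$. Gromov suggested that the two notions are related, and Manin and Prywes \cite{MP} pose the following question.

\begin{question} \label{Q2}
Is every closed quasiregularly elliptic manifold elliptic?
\end{question}

They show that the implication fails for open manifolds. For formal simply connected manifolds it follows by combining \cite{HP} with \cite{BGM}. In general, Gromov and Bonk--Heinonen \cite{BH} obtained a H\"older map rather than a Lipschitz one.

The third is Guth's sponge problem, which grew out of his width--volume inequality \cite{Guth}.

\begin{question} \label{Q3}
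Does every domain in $\R^n$ of volume $V$ have an embedding, which does not decrease the length of any path, into a ball of radius $C(n)V^{1/n}$?
\end{question}

\subsection{Main results}
Write $I^n=[-1,1]^n$. For a Lipschitz map $f$, let
\[\Lip_xf=\lim_{r\to0}\Lip\bigl(f|_{B(x,r)}\bigr).\]
If $f$ is a $C^1$ map between Riemannian manifolds, this is $|Df(x)|$. We write $\lVert Df\rVert_p$ for the $L^p$ norm of $x\mapsto\Lip_xf$.

\begin{thmA} \label{main}
Let $p>n$, and let $Y$ be any metric space.
\begin{enumerate}[(i)]
\item Let $f:I^n\to Y$ be a Lipschitz map with $\lVert Df\rVert_p\le\lambda$ and $\Lip_xf\le\lambda$ for $x\in\partial I^n$, where $\lambda>0$. Then there is a bilipschitz homeomorphism $\ph$ of $I^n$, fixing the boundary, such that $f\circ\ph$ is $C(n,p)\lambda$-Lipschitz.
\item Let $X$ be a closed connected Riemannian $n$-manifold and $f:X\to Y$ a Lipschitz map. Then there is a bilipschitz homeomorphism $\ph$ of $X$, isotopic to the identity, such that $\Lip(f\circ\ph)\le C(X,p)\lVert Df\rVert_p$.
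\end{enumerate}
\end{thmA}

The constants depend neither on $Y$ nor on $\Lip f$. In particular, on every set $[X,Y]$ of homotopy classes, the least Lipschitz constant and the least value of $\lVert Df\rVert_p$ agree to within a factor depending only on $X$ and $p$. So the growth and distortion functions studied in \cite{GrQHT,BM} can equally well be defined using $p$-energy.

Theorem \ref{main} is useful because maps arising in analysis often satisfy an $L^p$ bound with $p$ slightly larger than $n$, by Gehring's lemma. This lets us answer Question \ref{Q2}.

\begin{thmA} \label{QR}
Every closed quasiregularly elliptic manifold of dimension $n\ge2$ is elliptic.
\end{thmA}

It also answers Question \ref{Q1} for loops. A metric space is \emph{Lipschitz $1$-connected} if every $L$-Lipschitz map from $S^1$ extends to a $CL$-Lipschitz map from $D^2$, for a fixed $C$.

\begin{thmA} \label{dehn}
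The following are equivalent for a finite connected simplicial complex $Y$:
\begin{enumerate}[(i)]
\item The Dehn function of $\pi_1(Y)$ is at most quadratic.
\item Nullhomotopic $L$-Lipschitz maps $S^1\to Y$ have $C(Y)(L+1)$-Lipschitz nullhomotopies.
\end{enumerate}
Moreover, every asymptotic cone of such a group is Lipschitz $1$-connected. So is every proper geodesic space which satisfies a quadratic isoperimetric inequality at all scales, in the sense of \S\ref{S:dehn}.
\end{thmA}

Finally, we come within a subpolynomial factor of Question \ref{Q3}.

\begin{thmA} \label{sponge}
Let $\epsi>0$, and let $E\subset\R^n$ be a compact set of volume $V>0$ and diameter $\Delta$. There is a bilipschitz homeomorphism of $\R^n$ which does not decrease the length of any path in $E$ and maps $E$ into a ball of radius $C(n,\epsi)V^{1/n}(\Delta/V^{1/n})^\epsi$.
\end{thmA}

\subsection{What happens at the critical exponent?}
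For $n\ge2$, Theorem \ref{main} is false when $p=n$, even up to homotopy. Let $Y$ consist of two unit $n$-spheres joined by a segment of length $R$. A map $S^n\to Y$ of degree one on both spheres has Lipschitz constant at least $R/\pi$. But such maps exist with $n$-energy bounded independently of $R$, since points have zero $n$-capacity. The natural endpoint statement is instead:

\begin{conj}
Theorem \ref{main} holds with $L^p$ replaced by the Lorentz space $L^{n,1}$.
\end{conj}

This would remove the factor $(\Delta/V^{1/n})^\epsi$ from Theorem \ref{sponge}. Our proof loses a constant factor in volume at each step of a recursion, and it does not give the conjecture or a full answer to Question \ref{Q3}.

\subsection{Walls and inflation}
The derivative of $f$ is large only on a set of small volume, which we cover by cubes. We first reparametrize so that the derivative is of average size near the walls of these cubes. This uses the theorem in lower dimensions, together with a generic choice of position in the manner of Federer and Fleming. Each cube then poses a smaller instance of the same problem, which we solve by induction.

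The resulting bound inside the cubes is worse than the one we want by a large but fixed factor. We recover that factor by giving each cube more room in the domain. This distorts everything outside the cubes, but the derivative there is bounded by a constant which does not involve the inductive hypothesis. Hence nothing accumulates from scale to scale. The idea of enlarging the self-similar parts of a map at the expense of the layers between them comes from \cite{BGM}, where the parts fill the whole domain and a logarithm is lost.

To make room, we need a bilipschitz map which increases the volume of an arbitrary small union of cubes. Jacobians of bilipschitz maps cannot be prescribed exactly \cite{BK,McM}, but an inequality is enough. In the plane such maps were constructed by Fischer and Kneuss \cite{FK}, using the covering theorem of Alberti, Cs\"ornyei and Preiss \cite{ACP}. In general we obtain them by duality. The key step, which plays a weak type estimate against positivity, is borrowed from De Philippis and Rindler \cite{DPR}, and we make no claim of novelty for Lemma \ref{field}.

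\subsection{How to read this paper}
Section \ref{S:weights} restates Theorem \ref{main} without reference to a target. Sections \ref{S:inflate} and \ref{S:walls}, which are independent of each other, construct the two kinds of homeomorphisms described above. Section \ref{S:main} combines them to prove Theorems \ref{main} and \ref{sponge}. Sections \ref{S:QR} and \ref{S:dehn} prove Theorems \ref{QR} and \ref{dehn}, and use only the statements obtained in Section \ref{S:main}.

\section{Weights and moves} \label{S:weights}

Cubes are closed and have sides parallel to the axes. We write $s(Q)$ for the side length of $Q$ and $tQ$ for the concentric cube of side $ts(Q)$. The volume of $E$ is $|E|$, and $\fint$ denotes an average. Unless we say otherwise, $c$ and $C$ are positive constants which depend only on $n$ and $p$.

A \emph{weight} is a bounded upper semicontinuous function $\omega\ge0$. The basic example is $x\mapsto\Lip_xf$. On a length space, its supremum is $\Lip f$. A \emph{move} in a box $Q$ is a bilipschitz homeomorphism of $Q$ which is the identity near $\partial Q$; we extend it by the identity outside $Q$. A bilipschitz map $\ph$ acts on weights by
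\[\ph^*\omega(x)=\omega(\ph(x))\Lip_x\ph.\]
By the chain rule, $(\ph\circ\psi)^*\omega\le\psi^*\ph^*\omega$, and if $\Lip_xf\le\omega(x)$ for all $x$, then $\Lip_x(f\circ\ph)\le\ph^*\omega(x)$. So we may change coordinates in several steps, and we may replace the weight by a larger one at any time. Theorem \ref{main}(i) is a special case of the following.

\begin{thm} \label{weights}
For $p>n$ there is a constant $C_*=C_*(n,p)$ with the following property. Let $\omega$ be a weight on an $n$-cube $Q$ and $\lambda>0$. If $\omega\le\lambda$ on $\partial Q$ and $\fint_Q\omega^p\le\lambda^p$, then there is a move $\ph$ in $Q$ with $\ph^*\omega\le C_*\lambda$.
\end{thm}

We will use two standard constructions.
\begin{itemize}
\item \emph{Continuous majorants.} If $\omega$ is a compactly supported weight on $\R^n$, the continuous functions $\omega_i(x)=\max_y(\omega(y)-i|x-y|)$ decrease to $\omega$ and have the same supremum. In particular $\int\omega_i^p\to\int\omega^p$. If $\omega\le a$ outside a compact set, then $\omega_i\le a$ outside any given neighborhood of that set once $i$ is large.
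\item \emph{The Alexander trick.} If $h$ is a move in $I^k$, then $A_s(y)=s\,h(y/s)$, $0\le s\le1$, is an isotopy through moves from the identity to $h$. It is $C(1+\Lip h)$-Lipschitz in $(y,s)$, and $A_s^{-1}(y)$ is also Lipschitz in $(y,s)$.
\end{itemize}

We prove Theorem \ref{weights} by induction on $n$. For $n=1$, normalize so that $\lambda=1$ and $Q=I^1$, and choose a continuous $w\ge\max(\omega,1)$ with $\int w\le C$. Let $\ph$ be the identity on two short end intervals on which $\omega<2$. In between, let it have constant speed with respect to $w\,|dx|$. This proves the base case, and from now on $n\ge2$.

\section{Inflating small sets} \label{S:inflate}

We start with an infinitesimal statement.

\begin{lem} \label{field}
There is a $K_0=K_0(n)$ such that for every compact $E\subset\R^n$ and every $\ell$ with $|E|<\ell^n/2$, there is a smooth vector field $v$ on $\R^n$ with
\[\dv v\ge1\text{ on }E,\qquad|Dv|\le K_0,\qquad|v|\le\sqrt n\,K_0\ell.\]
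\end{lem}

\begin{proof}
Rescale so that $\ell=1$ and project $E$ to the torus $T^n=\R^n/\mathbb Z^n$. It is enough to find a field on the torus satisfying the first two conditions, since the third then holds after subtracting a constant.

Suppose there is none. Then the convex set $\{\dv v|_E:|Dv|\le K_0\}\subset C(E)$ misses the open convex set $\{g>1\}$. By the Hahn--Banach theorem, there is a probability measure $\mu$ on $E$ with
\[\Bigl|\int\dv v\,d\mu\Bigr|\le K_0^{-1}\lVert Dv\rVert_\infty\qquad\text{for all smooth }v.\]
Applying Hahn--Banach again, we obtain a matrix-valued measure $T$ of total mass at most $K_0^{-1}$ such that $\partial_i\mu=\sum_j\partial_jT_{ij}$. Convolve $\mu$ and $T$ with a mollifier of small support. Then they become smooth, and $\mu$ still vanishes on at least half of the torus. Moreover,
\[\mu-1=\sum_{i,j}\partial_i\partial_j\Delta^{-1}T_{ij}.\]
The operators $\partial_i\partial_j\Delta^{-1}$ are of weak type $(1,1)$, so $|\{|\mu-1|\ge1\}|\le C(n)/K_0$. This is a contradiction if $K_0>2C(n)$.
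\end{proof}

Next we integrate these fields. We have no good upper bound on their divergence, so we inflate each cube only while it is still too small.

\begin{lem} \label{flow}
There are constants $c_0,K_1>0$, depending on $n$, with the following property. Let $Q_1,\dots,Q_r\subset\frac12I^n$ be cubes with disjoint interiors, and let $D\ge3$ satisfy
\begin{equation} \label{small}
D\sum\nolimits_j|Q_j|\le c_0(\log D)^{-n}.
\end{equation}
Set $T=\log D$. Then there is a $K_1$-Lipschitz vector field $v_t$, $0\le t\le T$, piecewise constant in $t$ and compactly supported in the interior of $I^n$, whose flow $\Psi_t$ satisfies $|\Psi_T(Q_j)|\ge D|Q_j|$ for all $j$.
\end{lem}

\begin{proof}
Let $\ell=(7D\sum|Q_j|)^{1/n}$. We use fields given by Lemma \ref{field} for this $\ell$, multiplied by a fixed cutoff function equal to $1$ on $\frac34I^n$. If $c_0$ is small, these are $K_1$-Lipschitz and move points by at most $1/4$ in time $T$. So the images of the cubes stay in $\frac34I^n$.

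Every $\Psi_t$ will be $e^{K_1T}$-bilipschitz. Hence we can fix in advance a $\rho>0$ such that the closed $\rho$-neighborhood of $\Psi_t(Q_j)$ has volume at most $|\Psi_t(Q_j)|+D|Q_j|$. Divide $[0,T]$ into steps of length $\tau$, so short that during a step no point moves by $\rho$ and no volume is halved.

At the start $t$ of a step, call $Q_j$ \emph{deficient} if $|\Psi_t(Q_j)|<2D|Q_j|$. Apply Lemma \ref{field} to the closed $\rho$-neighborhood of the images of the deficient cubes. This set has volume at most $3D\sum|Q_j|<\ell^n/2$. During the step, the volume of each deficient cube grows by a factor of at least $e^\tau$, while any other cube keeps volume at least $D|Q_j|$. By induction, $|\Psi_t(Q_j)|\ge e^t|Q_j|$ at the end of every step.
\end{proof}

The sets $\Psi_T(Q_j)$ may be badly shaped. We can nevertheless use a definite fraction of their volume if we fill them with much smaller cubes.

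\begin{lem} \label{pack}
Let $Q_j$ and $D$ be as in Lemma \ref{flow}. There is an $a=a(n,D)>0$ with the following property. Divide each $Q_j$ into $N^n$ equal cubes $q$, and let $\lambda_q\ge1$ be numbers such that
\begin{equation} \label{demands}
\sum_{q\subset Q_j}\lambda_q^n|q|\le8^{-n}D|Q_j|\qquad\text{and}\qquad\lambda_qs(q)\le\tfrac14a\,s(Q_j)\text{ for }q\subset Q_j.
\end{equation}
Then for every $\theta\in(0,1)$ there is a move $\psi$ in $I^n$ with $\Lip\psi\le C(n,D,N,\theta)$ such that $\Lip_x\psi\le1/\lambda_q$ whenever $\psi(x)\in(1-\theta)q$.
\end{lem}

\begin{proof}
Let $s_j=s(Q_j)$, $M=e^{K_1T}$ and $A_j=\Psi_T(Q_j)$. The set of points within $2\sqrt n\,as_j$ of $\partial A_j$ has volume at most $CM^{n+1}a|Q_j|$. So for small $a$, the cubes of the grid of mesh $as_j$ which lie in the interior of $A_j$ have total volume at least $D|Q_j|/2$.

For $q\subset Q_j$, let $r_q$ be the number of the form $2^{-i}as_j$ in $[2\lambda_qs(q),4\lambda_qs(q))$. By \eqref{demands}, $i\ge0$ and $\sum_{q\subset Q_j}r_q^n\le D|Q_j|/2$. Placing them in decreasing order of size as dyadic subcubes of the grid cubes, we find cubes $R_q\subset A_j$ of side $r_q$ with disjoint interiors.

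Let $y_q$ be the center of $R_q$, let $x_q=\Psi_T^{-1}(y_q)$, and let $\gamma_q(t)=\Psi_t(x_q)$. Since $r_q\ge2s_j/N$, the points $\gamma_q(t)$ with $q\subset Q_j$ are at distance at least $s_j/(NM)$ from each other and from the complement of $\Psi_t(Q_j)$. We build $\psi$ out of three moves. Below, a \emph{tiny} cube belonging to $q\subset Q_j$ is one of side $\epsi s_j$, where $\epsi=\epsi(n,D,N)$ is sufficiently small.

First, there is a $C$-Lipschitz move $\alpha$, radial in each $R_q$, which maps $\frac12R_q$ homothetically onto the tiny cube centered at $y_q$.

Second, let $\delta_j=s_j/(10NM)$, and let $\chi$ be a cutoff function equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. The field
\[v'_t(x)=v_t(x)+\sum_j\sum_{q\subset Q_j}\chi\Bigl(\frac{x-\gamma_q(t)}{\delta_j}\Bigr)\bigl(v_t(\gamma_q(t))-v_t(x)\bigr)\]
is $CK_1$-Lipschitz, because the summands have disjoint supports. Its time $T$ flow $\Psi'$ is a $C(n,D)$-bilipschitz move which translates the tiny cube centered at $x_q$ to the one centered at $y_q$.

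Third, after rescaling $Q_j$ to unit size, the points $x_q$ form a configuration which lies in a fixed compact subset of the configuration space of $N^n$ labeled points in the open cube. This space is connected since $n\ge2$. So the configuration can be joined to that of the centers of the cubes $q$ by a path of bounded length, along which the points stay a definite distance from each other and from the boundary. Carry the tiny cubes along this path by a flow which translates them, and then dilate radially in each $q$. This gives a $C(n,D,N,\theta)$-Lipschitz move $\beta$, supported in the $Q_j$, which maps the tiny cube centered at $x_q$ homothetically onto $(1-\theta/2)q$.

The move $\psi=\beta\circ\Psi'^{-1}\circ\alpha$ maps $\frac12R_q$ onto $(1-\theta/2)q$ by a homothety of ratio at most $2s(q)/r_q\le1/\lambda_q$.
\end{proof}

\section{Clearing walls} \label{S:walls}

In this section we fix $p>n$ and assume Theorem \ref{weights} in dimensions less than $n$, for all admissible exponents. Our aim is to reduce a weight to its average size near the faces of a family of cubes, without increasing its supremum or its $L^p$ norm by more than a constant factor. We first treat one face, assuming that its boundary has already been dealt with.

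\begin{lem} \label{handle}
Let $0\le k<n$ and $m=n-k$, and give $H=I^k\times I^m$ coordinates $(y,z)$. Let $\omega$ be a weight on $H$ such that
\[\int_H\omega^p\le1,\qquad\omega\le S\text{ for some }S\ge1,\qquad\omega(y,z)\le1\text{ for }y\notin\tfrac12I^k.\]
Then there is a move $\ph$ in $H$ such that $\int_H(\ph^*\omega)^p\le C$, $\ph^*\omega\le CS$, and $\ph^*\omega\le C$ on $\{|z|<1/8\}$.
\end{lem}

\begin{proof}
The plan is to apply Theorem \ref{weights} to a good slice $I^k\times\{a\}$, and then to thicken that slice. In the thickened region we interpolate back to the identity through a generic isotopy.

\subsubsection*{Choosing a slice}
By Fubini's theorem, there is an $a\in\R^m$ with $|a|\le c$ such that
\[\int_{I^k}\omega(y,a)^p\,dy\le C\qquad\text{and}\qquad\int_H\omega^p\,|z-a|^{1-m}\le C.\]
For small $c$ there is a $2$-bilipschitz move which preserves $y$ and equals $(y,z)\mapsto(y,z+a)$ on $\frac78I^k\times\{|z|\le\frac12\}$. After applying it, we may assume that these inequalities hold with $a=0$. The hypotheses continue to hold up to constants.

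Adding $1$ to a continuous majorant of $\omega(\cdot,0)$, we get a uniformly continuous function $w$ on $\R^k$ with
\[\omega(\cdot,0)<w,\qquad1\le w\le CS,\qquad\int_{2I^k}w^p\le C,\qquad w\le C\text{ outside }\tfrac58I^k.\]
By semicontinuity there is a positive $\epsi\le\min(1/S,1/4)$ such that $\omega(y,z)\le w(y)$ whenever $|z|\le\epsi$. If $k=0$, then $w\le C$ is just a number, and we skip the next two steps.

\subsubsection*{Reparametrizing the slice}
Consider the maximal function
\[w^\sharp(y)=\sup_{0<r\le1}\Bigl(\fint_{B(y,r)}w^p\Bigr)^{1/p}.\]
It is continuous, at least $w$, and at most $C$ on $\partial(\frac34I^k)$. By the weak type inequality, it has norm at most $C$ in $L^{p'}(I^k)$, where $p'=(p+k)/2$. Since $p'>k$, Theorem \ref{weights} gives a move $h$ in $\frac34I^k$ with
\begin{equation} \label{slice}
w^\sharp(h(y))\Lip_yh\le C\qquad\text{for all }y\in I^k.
\end{equation}
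In particular $\Lip h\le C$. Let $A_s$ be the Alexander isotopy of $h$.

\subsubsection*{A generic isotopy}
Fix a cutoff function $\kappa$ equal to $1$ on $\frac34I^k$ and supported in the interior of $\frac78I^k$. For $b\in\R^k$ with $|b|\le c$, the map $T_b(y)=y+\kappa(y)b$ is a $2$-bilipschitz move in $\frac78I^k$, and
\begin{equation} \label{shift}
w(T_b(y))\le C+w(y+b).
\end{equation}
Indeed, either $T_b(y)=y+b$ or $T_b(y)\notin\frac58I^k$. Let $\beta=p/(p-k)>1$. For $u\in B(0,c)$, define an isotopy from the identity to $h$ by
\[h_t=\begin{cases}T_{tu}&0\le t\le1,\\T_u\circ A_{t-1}&1\le t\le2,\\T_{(3-t)^\beta u}\circ h&2\le t\le3.\end{cases}\]
It is $C$-Lipschitz in $(y,t)$. Let $L(y,t)$ be its local Lipschitz constant as a function of $(y,t)$, and let $W(y,t)=w(h_t(y))L(y,t)$. We claim that for some $u$,
\begin{equation} \label{generic}
\int_0^3\int_{I^k}W^p\,dy\,dt\le C.
\end{equation}
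For $t<1$, the inner integral is bounded because $h_t$ is $2$-bilipschitz. For $1<t<2$ and each $y$, the average of $W^p$ over $u$ is bounded by \eqref{shift}.

For $2<t<3$, put $s=3-t$ and $r=cs^\beta$. Then $L(y,t)\le C(\Lip_yh+s^{\beta-1})$. By \eqref{shift}, the average of $w(h_t(y))^p$ over $u$ is at most
\[C\fint_{B(h(y),r)}w^p\le C\min\bigl(w^\sharp(h(y))^p,\,r^{-k}\bigr).\]
Therefore the average of $W^p$ is at most
\[C\bigl(w^\sharp(h(y))\Lip_yh\bigr)^p+Cs^{(\beta-1)p-\beta k}.\]
The first term is bounded by \eqref{slice}, and the exponent in the second is zero. This proves the claim, and we fix such a $u$.

\subsubsection*{Thickening the slice}
Define continuous functions on $[0,\infty)$ as follows. The function $\tau$ equals $3$ on $[0,\frac18]$, is linear on $[\frac18,\frac14]$, and vanishes beyond $\frac14$. The function $\zeta(r)$ equals $4\epsi r$ on $[0,\frac14]$, is linear on $[\frac14,\frac12]$, and equals $r$ beyond $\frac12$. Let $\sigma(z)=\zeta(|z|)z/|z|$, and let $\chi$ be a cutoff function equal to $1$ on $\frac78I^k$ and supported in the interior of $I^k$. Let $\ph$ be the move
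\[(y,z)\mapsto\bigl(h_{\tau(|z|)}(y),z\bigr)\qquad\text{followed by}\qquad(y,z)\mapsto\bigl(y,\ \chi(y)\sigma(z)+(1-\chi(y))z\bigr).\]
It is $C$-Lipschitz, so $\ph^*\omega\le CS$. If $y$ is not in the interior of $\frac78I^k$, then $\ph$ preserves $y$ and so $\ph^*\omega\le C$. For the remaining $y$ there are three regions.
\begin{itemize}
\item If $|z|<\frac18$, then $\ph(y,z)=(h(y),4\epsi z)$. So $\ph^*\omega\le w(h(y))(\Lip_yh+4\epsi)\le C$.
\item If $\frac18<|z|<\frac14$, then in the same way $\ph^*\omega\le CW(y,\tau(|z|))+C$. This is bounded in $L^p$ by \eqref{generic}.
\item If $|z|>\frac14$, then $\ph(y,z)=(y,\sigma(z))$, and the Jacobian of $\sigma$ is at least $c|\sigma(z)|^{m-1}$. So the integral of $(\ph^*\omega)^p$ over this region is at most $C\int_H\omega^p|z|^{1-m}\le C$. \qedhere
\end{itemize}
\end{proof}

A \emph{balanced tiling} is a locally finite tiling of $\R^n$ by dyadic cubes in which the sides of any two cubes that meet differ by at most a factor of $2$.

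\begin{lem} \label{skeleton}
There are $t>1$ and $\theta\in(0,1)$, depending only on $n$, with the following property. Let $\mathcal P$ be a balanced tiling, $\mathcal P_0\subset\mathcal P$ a finite subset, and $w$ a positive weight on $\R^n$. Put $m_q=(\fint_{tq}w^p)^{1/p}$. Then there is a composition of moves $\ph$, supported in $\bigcup_{q\in\mathcal P_0}tq$ and displacing points by at most $t\max_{q\in\mathcal P_0}s(q)$, such that:
\begin{enumerate}[(i)]
\item for all $q\in\mathcal P$, we have $\sup_q\ph^*w\le C\sup_{tq}w$ and $\fint_q(\ph^*w)^p\le Cm_q^p$;
\item for all $q\in\mathcal P_0$, we have $\ph^*w\le Cm_q$ on the closure of $q\setminus(1-\theta)q$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a face of a cube of $\mathcal P$ a \emph{cell} if it contains no smaller such face of the same dimension. The relative interiors of the cells partition $\R^n$. For a cell $\sigma$, let $s_\sigma$ be the side of the smallest cube of $\mathcal P$ containing it. Let $\mathcal K$ be the complex of cells contained in the boundaries of the cubes of $\mathcal P_0$. Write $q^{(j)}$ for the union of the cubes which can be reached from $q$ by passing at most $j$ times to a cube that meets the current one.

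We apply moves in stages $k=0,\dots,n-1$. After stage $k$, the current weight will satisfy (i) with $tq$ replaced by $q^{(k+1)}$. It will also satisfy the following, for some $\theta_k=\theta_k(n)>0$:
\begin{quote}
If $\sigma\subset q$ is a cell of $\mathcal K$ of dimension at most $k$, then the weight is at most $C(\fint_{q^{(k+1)}}w^p)^{1/p}$ on the $\theta_ks_\sigma$-neighborhood of $\sigma$.
\end{quote}
Set $\theta_{-1}=1$. At stage $k$, for each $k$-cell $\sigma$ of $\mathcal K$, let $H_\sigma$ be the product of $(1-\theta_{k-1}/4)\sigma$ with a normal $(n-k)$-cube of side $\eta_ks_\sigma$ centered on $\sigma$. If $\eta_k$ is small enough compared to $\theta_{k-1}$, then:
\begin{itemize}
\item the $H_\sigma$ are disjoint, and $H_\sigma$ is at distance at least $\eta_ks_\sigma$ from every other cell of dimension at most $k$;
\item $H_\sigma$ meets only the cubes which contain $\sigma$;
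\item the part of $H_\sigma$ lying over $\sigma\setminus(1-\theta_{k-1}/2)\sigma$, which we call its \emph{rim}, is inside the neighborhoods treated at stage $k-1$.
\end{itemize}
After rescaling, $H_\sigma$ and its rim are $C$-bilipschitz to $H$ and $\{y\notin\frac12I^k\}$ in Lemma \ref{handle}. Apply that lemma in each $H_\sigma$, normalizing the weight by the larger of its $L^p$ average on $H_\sigma$ and its supremum on the rim.

This normalizing factor is at most the supremum of the weight on $H_\sigma$. By induction it is also at most $C(\fint_{q^{(k+1)}}w^p)^{1/p}$ for each $q\supset\sigma$. This gives (i) at stage $k$. Now take $\theta_k$ small compared to $\eta_k$. A point in the $\theta_k$-neighborhood of a cell of dimension at most $k$ either lies in the central part of some $H_\sigma$, where Lemma \ref{handle} gives the required bound, or lies outside all the $H_\sigma$ and in a neighborhood treated earlier. This completes the induction.

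Finally, $q^{(n)}\subset tq$ for some $t=t(n)$. Enlarging $t$ if necessary gives the bound on displacement, since there are only $n$ stages.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{sponge}} \label{S:main}

\begin{proof}[Proof of Theorem \ref{weights}]
Assume the theorem in lower dimensions. We will find $C_*\ge1$ such that, for every $S\ge2$, the conclusion for all weights with $\sup\omega\le S\lambda/2$ implies the conclusion for all weights with $\sup\omega\le S\lambda$. This suffices, because the conclusion is trivial when $\sup\omega\le\lambda$.

Normalize so that $Q=I^n$ and $\lambda=1$. We use a large number $\Lambda$ and a large power of two $N$, to be chosen in that order. The constants $C$, $C_1$, $C_2$ below do not depend on $\Lambda$, $N$, $S$ or $C_*$.

\subsubsection*{Moving away from the boundary}
By semicontinuity, $\omega<2$ outside the interior of $(1-\delta)I^n$ for some small $\delta>0$. Let $\ph_0$ be a $C$-Lipschitz radial move which maps $\frac14I^n$ homothetically onto $(1-\delta)I^n$. Adding $1$ to a continuous majorant of $\ph_0^*\omega$, we obtain a uniformly continuous $w\ge1$ on $\R^n$ with
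\[\ph_0^*\omega\le w\le CS,\qquad\int_{I^n}w^p\le C,\qquad w\le C\text{ outside }\tfrac13I^n.\]

\subsubsection*{Choosing the cubes}
Let $G$ be the open set on which the uncentered maximal function of $w^p$ exceeds $\Lambda^p$, and let $F$ be its complement. For large $\Lambda$ we have $G\subset\frac12I^n$ and $|G|\le C\Lambda^{-p}$. On $F$ we have $w\le\Lambda$, so there is an $\epsi>0$ such that $w\le2\Lambda$ within distance $2\epsi$ of $F$. Set
\[d(x)=\max(\dist(x,F),\epsi).\]
Let $t$ and $\theta$ be as in Lemma \ref{skeleton}. Let $\mathcal W$ be the set of maximal dyadic cubes $Q$ with $s(Q)\le c\min_Qd$, where $c$ is so small that $\mathcal W$ is a balanced tiling and $\operatorname{diam}(tQ)\le\frac12\min_Qd$. By maximality, each $Q\in\mathcal W$ is within distance $Cs(Q)$ of $F$. Hence
\begin{equation} \label{avg}
\fint_{tQ}w^p\le C\Lambda^p.
\end{equation}
Call $Q\in\mathcal W$ a \emph{block} if $w>2\Lambda$ somewhere on $tQ$. Such a point has distance more than $2\epsi$ from $F$. This forces $d=\dist(\cdot,F)$ on $Q$, and so $tQ\subset G$. Thus there are finitely many blocks, they lie in $\frac12I^n$, and their total volume is at most $C\Lambda^{-p}$.

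\subsubsection*{Clearing the walls}
Divide every cube of $\mathcal W$ into $N^n$ equal cubes. This gives a balanced tiling $\mathcal P$. Let $\mathcal P_0$ consist of those of its cubes which lie in blocks. Lemma \ref{skeleton} gives a move $\ph_1$ in $I^n$. Put $\omega_1=\ph_1^*w$. Then $\omega_1\le CS$ everywhere, and $\omega_1\le C\Lambda$ outside the blocks.

For $q\in\mathcal P_0$, let $\lambda_q=C_1(\Lambda+m_q)$. Here $C_1\ge1$ is chosen so that $\omega_1\le\lambda_q$ on the closure of $q\setminus(1-\theta)q$ and $\fint_{(1-\theta)q}\omega_1^p\le\lambda_q^p$. The cubes $tq$ with $q$ in a given block $Q$ lie in $tQ$ and have bounded overlap. So \eqref{avg} gives $\sum_{q\subset Q}\lambda_q^p|q|\le C\Lambda^p|Q|$. From this and H\"older's inequality,
\begin{equation} \label{lambdas}
\sum_{q\subset Q}\lambda_q^n|q|\le C_2\Lambda^n|Q|\qquad\text{and}\qquad\lambda_q\le C_2\Lambda N^{n/p}.
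\end{equation}

\subsubsection*{The inductive hypothesis}
If $\Lambda$ is large, then $\sup\omega_1\le CS\le S\lambda_q/2$. So we may apply the inductive hypothesis to $\omega_1$ in each $(1-\theta)q$. Let $\ph_2$ be the composition of the resulting moves, and let $\omega_2=\ph_2^*\omega_1$. Then
\begin{equation} \label{twobounds}
\omega_2\le C_*\lambda_q\ \text{ on }(1-\theta)q\text{ for }q\in\mathcal P_0,\qquad\omega_2\le C\Lambda N^{n/p}\ \text{ elsewhere}.
\end{equation}

\subsubsection*{Making room}
Let $D=8^nC_2\Lambda^n$. The total volume of the blocks, multiplied by $D$, is at most $C\Lambda^{n-p}$. Since $p>n$, we can now fix $\Lambda=\Lambda(n,p)$ so that \eqref{small} holds along with the earlier requirements. This determines $a$ in Lemma \ref{pack}. Using $p>n$ once more, fix $N=N(n,p)$ so that $C_2\Lambda N^{n/p-1}\le a/4$. Then \eqref{lambdas} implies \eqref{demands}.

Let $\psi$ be the move given by Lemma \ref{pack}. By \eqref{twobounds}, $\psi^*\omega_2\le C_*$ on the preimage of each $(1-\theta)q$. Everywhere else,
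\[\psi^*\omega_2\le C(n,D,N,\theta)\cdot C\Lambda N^{n/p}.\]
The right side depends only on $n$ and $p$, and we take $C_*$ to be the larger of it and $1$. Then $\ph=\ph_0\circ\ph_1\circ\ph_2\circ\psi$ satisfies $\ph^*\omega\le C_*$.
\end{proof}

This proves Theorem \ref{main}(i). We also record a version without boundary conditions.

\begin{cor} \label{local}
Let $p>n$, and let $\omega$ be a weight on $2I^n$ with $\lVert\omega\rVert_p\le\lambda$, where $\lambda>0$. Then there is a move $\ph$ in $2I^n$ such that $\ph(I^n)\supset\frac12I^n$ and $\ph^*\omega\le C\lambda$ on $I^n$.
\end{cor}

\begin{proof}
Apply Lemma \ref{skeleton} to the weight $\omega+\lambda$, a uniform tiling of small mesh depending on $n$, and the cubes of this tiling which lie in $I^n$. The resulting move displaces points by less than $1/2$, and the new weight is at most $C\lambda$ both on $\partial I^n$ and in $L^p(I^n)$. Now apply Theorem \ref{weights} in $I^n$.
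\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $\lambda=\lVert Df\rVert_p$. If $\lambda=0$, then $f$ is constant. Otherwise, let $\omega(x)=\Lip_xf+\lambda$, and fix a smooth triangulation of $X$.

We repeat the proof of Lemma \ref{skeleton}, now with constants depending on $X$. At stage $k$, take for each $k$-simplex $\sigma$ a thin tubular neighborhood $H_\sigma$ of a slightly shrunken copy of $\sigma$. As before, these can be chosen disjoint from each other and from the $(k-1)$-skeleton, with their rims in the region already treated. Each is bilipschitz to $I^k\times I^{n-k}$, so Lemma \ref{handle} applies. After stage $n-1$, the weight is at most $C\lambda$ in $L^p(X)$ and on the $(n-1)$-skeleton. Each $n$-simplex is bilipschitz to a cube, and we finish by applying Theorem \ref{weights} in each of them. All the moves used are isotopic to the identity by the Alexander trick.
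\end{proof}

\begin{proof}[Proof of Theorem \ref{sponge}]
We may assume $\epsi<1$, and after a similarity that $\Delta=1/2$ and $E\subset\frac12I^n$. Let $p=n/(1-\epsi)$. Apply Theorem \ref{weights} to the indicator function of $E$, with $\lambda=V^{1/p}$. The resulting move satisfies $\Lip_x\ph\le C_*V^{1/p}$ whenever $\ph(x)\in E$. So the map $C_*V^{1/p}\ph^{-1}$ does not decrease lengths of paths in $E$. It sends $E$ into a ball of radius $CV^{1/p}=CV^{1/n}V^{-\epsi/n}$.
\end{proof}

\section{Proof of Theorem \ref{QR}} \label{S:QR}

Let $f:\R^n\to M$ be a nonconstant quasiregular map. We must produce a Lipschitz map of positive asymptotic degree. Write $J=\det Df\ge0$ and $A(B)=\int_BJ$.

\subsubsection*{Reduction to manifolds with cohomology}
By a theorem of Varopoulos \cite[Theorem X.5.1]{VSC}, $\pi_1(M)$ is virtually nilpotent. So $M$ has a finite cover which is either simply connected or has $b_1>0$. The map $f$ lifts to this cover, and ellipticity descends from it, so we may replace $M$ by the cover. A simply connected rational homology sphere receives a map of positive degree from $S^n$, hence from $T^n$, and is therefore elliptic. We may thus assume that $H^j(M;\R)\ne0$ for some $0<j<n$.

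Under this assumption, Prywes \cite{Pry} proved the reverse H\"older inequality
\[\fint_BJ\le C\Bigl(\fint_{2B}J^{n/(n+1)}\Bigr)^{(n+1)/n}\]
for every ball $B\subset\R^n$. Here and in the rest of this section, constants may depend on $M$ and $K$. By Gehring's lemma \cite[Ch.~V]{Gia} and quasiregularity, there is a $p>n$ such that for every ball,
\begin{equation} \label{RH}
\Bigl(\fint_B|Df|^p\Bigr)^{1/p}\le C\Bigl(\fint_{2B}J\Bigr)^{1/n}.
\end{equation}
In particular, $\int_{B(0,R)}|Df|^p\le CR^{n-p}A(B(0,2R))^{p/n}$. Since $f$ is nonconstant, $A(\R^n)=\infty$.

\subsubsection*{Doubling balls}
The next step is a form of Rickman's hunting lemma. Let $t=8\sqrt n$. For any ball $B$, the ball $tB$ is covered by $D_0=D_0(n)$ balls centered in $tB$ with half the radius of $B$. We claim that there are balls with $A(B)$ arbitrarily large and
\[A(tB)\le2D_0A(B).\]
If not, then every ball with $A(B)$ large would yield a ball of half the radius, centered in $tB$, with at least twice the mass. Iterating gives balls of unbounded mass in a bounded region, which is impossible.

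\subsubsection*{Lipschitz maps on large balls}
Take such a ball, rescale it to $B=B(0,\frac12)$, and write $A=A(B)$. By \eqref{RH}, $\lVert Df\rVert_{L^p(2I^n)}\le CA^{1/n}$. Since $p>n$, we can approximate $f$ in $W^{1,p}(2I^n)$ by a smooth map $f'$ to $M$. We choose $f'$ to satisfy the same bound, with $\lVert\det Df'-J\rVert_{L^1(2I^n)}\le A/2$.

Apply Corollary \ref{local} to the weight $|Df'|$. Then $g=f'\circ\ph$ is $CA^{1/n}$-Lipschitz on $I^n$. Since $J\ge0$ and $\ph(I^n)\supset B$,
\[\int_{I^n}g^*d\vol_M=\int_{\ph(I^n)}\det Df'\ge A/2.\]
Identify the cube with a ball by a bilipschitz map and rescale. We obtain radii $R_i\to\infty$ and $1$-Lipschitz maps $g_i:B(0,R_i)\to M$ with $\int g_i^*d\vol_M\ge cR_i^n$.

\subsubsection*{Gluing}
Pass to a subsequence in which $R_i/R_{i-1}>6$ and $R_i/R_{i-1}\to\infty$. Let $\rho_i$ be the continuous function which equals $r$ on $[6R_{i-1},R_i]$, and which falls linearly to $0$ at $3R_{i-1}$ and at $2R_i$. Define
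\[F(x)=g_i\bigl(\rho_i(|x|)\,x/|x|\bigr)\qquad\text{for }3R_{i-1}\le|x|\le2R_i.\]
For $2R_i\le|x|\le3R_i$, let $F$ depend only on $|x|$ and follow a shortest path from $g_i(0)$ to $g_{i+1}(0)$. Extend $F$ by a constant over the innermost ball. Then $F$ is Lipschitz and
\[\int_{B(0,R_i)}F^*d\vol_M\ge cR_i^n-CR_{i-1}^n.\]
Therefore $M$ is elliptic. \qed

\section{Proof of Theorem \ref{dehn}} \label{S:dehn}

By a \emph{triangulated disk} we mean a $\Delta$-complex homeomorphic to $D^2$, metrized by unit equilateral triangles. A geodesic space $X$ satisfies a \emph{quadratic isoperimetric inequality at scale $\epsi$ with constant $A$} if the following holds for all $m\ge1$. Every cyclic sequence of $m$ points with consecutive distances at most $\epsi$ extends to a map from the vertices of a triangulated disk, with $m$ boundary edges and at most $Am^2$ triangles, which sends adjacent vertices at most $\epsi$ apart. We say it does so \emph{at all scales} if this holds for every $\epsi>0$ with the same $A$. For a finite complex $Y$, the Dehn function of $\pi_1(Y)$ is at most quadratic if and only if the universal cover satisfies such an inequality at some scale.

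In this section, constants depend only on $A$ unless stated otherwise. The main step is a statement about the disks themselves. We parametrize them conformally and obtain higher integrability from the isoperimetric inequality, as Lytchak and Wenger do in \cite{LW}. To avoid questions of boundary regularity we first attach a collar, a device used for example in \cite{Cre}.

\begin{prop} \label{disk}
Let $Z$ be a triangulated disk with $m$ boundary edges, in which every simple edge loop of length $k$ encloses at most $Ak^2$ triangles. Then the constant speed parametrization $S^1\to\partial Z$ extends to a $Cm$-Lipschitz map $D^2\to Z$.
\end{prop}

\begin{proof}
Attach to $Z$ the cylinder $\partial Z\times[0,\infty)$, tiled by unit squares. Call the result $Z_\infty$, and let $Z_1$ be the part of height at most $m$.

\subsubsection*{An isoperimetric inequality}
Let $W\subset Z_1$ be a union of triangles and squares whose boundary has $k$ edges. We claim that it has at most $Ck^2$ cells. If $k\ge m$, this holds because $Z_1$ has at most $(A+1)m^2$ cells.

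Suppose $k<m$. Every column of squares that meets the interior of $W$ contains a horizontal edge of $\partial W$. So there are at most $k$ such columns, and in particular some column is missed. Every row that meets the interior of $W$ therefore contains a vertical edge of $\partial W$. It follows that $W$ contains at most $k^2$ squares. The union of the triangles of $W$ has at most $2k$ boundary edges. These split into simple loops, and the disks they bound cover all the triangles of $W$. So there are at most $4Ak^2$ triangles, which proves the claim.

Now let $\Omega\subset Z_1$ be a domain bounded by a smooth curve of length $\ell$. Let $W$ be the union of the cells more than half of which lie in $\Omega$. By the relative isoperimetric inequality in each cell, $\Omega\setminus W$ has area at most $C\ell^2$. By the same inequality in the union of two adjacent cells, each edge of $\partial W$ has a definite length of $\partial\Omega$ next to it. So $\partial W$ has at most $C\ell$ edges, and
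\begin{equation} \label{iso}
\operatorname{area}(\Omega)\le C\ell^2.
\end{equation}

\subsubsection*{Uniformization}
The surface $Z_\infty$ is flat apart from cone points at vertices of $Z$. Its cylindrical end is conformally $\{|\zeta|>1\}$, with the point $\zeta$ at height $\frac m{2\pi}\log|\zeta|$. So there is a conformal homeomorphism $u:\mathbb C\to Z_\infty$. We normalize it so that on the cylinder, $u^{-1}$ has the form $z(\zeta)=\zeta+\sum_{j\ge1}b_j\zeta^{-j}$.

The area theorem gives $\sum j|b_j|^2\le1$. Hence for $|\zeta|\ge2$ we have $|z-\zeta|\le1$ and $|z'-1|\le1/3$. It follows that $u^{-1}(Z)\subset\{|z|\le3\}$, that $|Du|\le m$ for $|z|>3$, and that $u(B(0,100))\subset Z_1$.

For a disk $B(x,2\rho)\subset B(0,100)$ and almost every $r\in(\rho,2\rho)$, \eqref{iso} gives
\[\Bigl(\int_{B(x,\rho)}|Du|^2\Bigr)^{1/2}\le C\int_{\partial B(x,r)}|Du|.\]
Integrating in $r$ yields the reverse H\"older inequality
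\[\Bigl(\fint_{B(x,\rho)}|Du|^2\Bigr)^{1/2}\le C\fint_{B(x,2\rho)}|Du|.\]
By Gehring's lemma \cite[Ch.~V]{Gia}, there is a $p=p(A)>2$ such that
\[\lVert Du\rVert_{L^p(4I^2)}\le C\operatorname{area}(Z_1)^{1/2}\le Cm.\]

\subsubsection*{Reparametrization}
Let $\pi:Z_\infty\to Z$ be the projection of the cylinder to $\partial Z$, followed by the radial map of the $\frac14$-ball about each vertex which collapses the $\frac18$-ball to that vertex. Then $\pi$ is $2$-Lipschitz and locally constant near the cone points. So $\pi\circ u$ is a Lipschitz map on $4I^2$, and its local Lipschitz constant is at most $2|Du|$ away from the preimages of the cone points.

By Theorem \ref{main}(i), it can be reparametrized relative to the boundary to be $Cm$-Lipschitz. The boundary curve is a $Cm$-Lipschitz loop in $\partial Z$ of degree $\pm1$. After a reflection if necessary, a straight line homotopy in the universal cover of $\partial Z$ joins it to the constant speed parametrization. This homotopy is also $Cm$-Lipschitz.
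\end{proof}

\begin{cor} \label{coarse}
Suppose $X$ satisfies a quadratic isoperimetric inequality at scale $\epsi$ with constant $A$. Then every $L$-Lipschitz map $f:S^1\to X$ extends to a map $F:D^2\to X$, not necessarily continuous, with
\[d(F(x),F(y))\le C(L|x-y|+\epsi).\]
\end{cor}

\begin{proof}
Sample $f$ at $m=\lceil2\pi L/\epsi\rceil+2$ equally spaced points. Fill this sequence by a triangulated disk $Z$ with as few triangles as possible. By minimality, $Z$ satisfies the hypothesis of Proposition \ref{disk}; let $g:D^2\to Z$ be the resulting map. For $x$ in the interior of $D^2$, let $F(x)$ be the image in $X$ of a vertex of $Z$ nearest to $g(x)$. The edge path distance between vertices of $Z$ is at most $C$ times their distance in $Z$. So
\[d(F(x),F(y))\le C\epsi(m|x-y|+1)\le C(L|x-y|+\epsi).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{dehn}]
The implication (ii) $\Rightarrow$ (i) follows from the area of the nullhomotopy. For (i) $\Rightarrow$ (ii), lift the loop to the universal cover and apply Corollary \ref{coarse}. Triangulate $D^2$ by uniformly shaped triangles of size about $1/(L+1)$. Map the vertices by $F$, the boundary edges by the given loop, and the other edges to geodesics. After rescaling each triangle to unit size, its boundary is a loop with Lipschitz constant at most $C(Y)$. Since $Y$ is a finite complex, such loops in the universal cover bound disks with Lipschitz constant at most $C'(Y)$. These disks fit together into an $O(L+1)$-Lipschitz nullhomotopy.

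An $L$-Lipschitz loop in an asymptotic cone is the ultralimit of $2L$-Lipschitz loops in rescaled copies of the universal cover. These copies satisfy the isoperimetric inequality with a fixed constant at scales tending to zero. So the ultralimit of the extensions given by Corollary \ref{coarse} is a $CL$-Lipschitz disk. If $X$ is proper and satisfies the inequality at all scales, then the extensions for $\epsi\to0$ converge along an ultrafilter to a $CL$-Lipschitz disk in $X$ itself.
\end{proof}

\begin{thebibliography}{BGM24}

\bibitem[ACP05]{ACP} G.~Alberti, M.~Cs\"ornyei and D.~Preiss, \emph{Structure of null sets in the plane and applications}, European Congress of Mathematics, Eur. Math. Soc., 2005.

\bibitem[BGM24]{BGM} A.~Berdnikov, L.~Guth and F.~Manin, \emph{Degrees of maps and multiscale geometry}, Forum Math. Pi \textbf{12} (2024).

\bibitem[BM22]{BM} A.~Berdnikov and F.~Manin, \emph{Scalable spaces}, Invent. Math. \textbf{229} (2022).

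\bibitem[BH01]{BH} M.~Bonk and J.~Heinonen, \emph{Quasiregular mappings and cohomology}, Acta Math. \textbf{186} (2001).

\bibitem[BK98]{BK} D.~Burago and B.~Kleiner, \emph{Separated nets in Euclidean space and Jacobians of biLipschitz maps}, Geom. Funct. Anal. \textbf{8} (1998).

\bibitem[Cre22]{Cre} P.~Creutz, \emph{Plateau's problem for singular curves}, Comm. Anal. Geom. \textbf{30} (2022).

\bibitem[DR16]{DPR} G.~De Philippis and F.~Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. \textbf{184} (2016).

\bibitem[FW13]{FW} S.~Ferry and S.~Weinberger, \emph{Quantitative algebraic topology and Lipschitz homotopy}, Proc. Natl. Acad. Sci. USA \textbf{110} (2013).

\bibitem[FK19]{FK} J.~Fischer and O.~Kneuss, \emph{Bi-Sobolev solutions to the prescribed Jacobian inequality in the plane with $L^p$ bounds and applications to nonlinear elasticity}, J. Differential Equations \textbf{266} (2019).

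\bibitem[Gia83]{Gia} M.~Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton Univ. Press, 1983.

\bibitem[Gro99a]{GrMS} M.~Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Birkh\"auser, 1999.

\bibitem[Gro99b]{GrQHT} M.~Gromov, \emph{Quantitative homotopy theory}, Prospects in Mathematics, Amer. Math. Soc., 1999.

\bibitem[Gut07]{Guth} L.~Guth, \emph{The width-volume inequality}, Geom. Funct. Anal. \textbf{17} (2007).

\bibitem[HP25]{HP} S.~Heikkil\"a and P.~Pankka, \emph{De Rham algebras of closed quasiregularly elliptic manifolds are Euclidean}, Ann. of Math. \textbf{201} (2025).

\bibitem[LW17]{LW} A.~Lytchak and S.~Wenger, \emph{Area minimizing discs in metric spaces}, Arch. Ration. Mech. Anal. \textbf{223} (2017).

\bibitem[LWY20]{LWY} A.~Lytchak, S.~Wenger and R.~Young, \emph{Dehn functions and H\"older extensions in asymptotic cones}, J. Reine Angew. Math. \textbf{763} (2020).

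\bibitem[MP24]{MP} F.~Manin and E.~Prywes, \emph{On elliptic and quasiregularly elliptic manifolds}, arXiv:2410.19121.

\bibitem[McM98]{McM} C.~McMullen, \emph{Lipschitz maps and nets in Euclidean space}, Geom. Funct. Anal. \textbf{8} (1998).

\bibitem[Pap96]{Pap} P.~Papasoglu, \emph{On the asymptotic cone of groups satisfying a quadratic isoperimetric inequality}, J. Differential Geom. \textbf{44} (1996).

\bibitem[Pry19]{Pry} E.~Prywes, \emph{A bound on the cohomology of quasiregularly elliptic manifolds}, Ann. of Math. \textbf{189} (2019).

\bibitem[VSC92]{VSC} N.~Varopoulos, L.~Saloff-Coste and T.~Coulhon, \emph{Analysis and geometry on groups}, Cambridge Univ. Press, 1992.

\end{thebibliography}

\end{document}
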